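\documentclass[11pt,letterpaper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{propositionA}[theoremA]{Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
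\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\tr}{tr}

\title{Pfaffians and integral modularity for Eisenstein congruences over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a totally real field and $p\geq 5$ a prime that does not divide its discriminant, its class number or $\zeta_F(-1)$. At prime level, we present the weight-$2$ Eisenstein Hecke algebra over $F$ and the matching pseudodeformation ring by means of an alternating matrix. The two rings are isomorphic when the matrix has odd size. When it has positive even size they differ by a torsion ideal coming from its Pfaffian, and this happens for a positive proportion of levels over every $F\neq\Q$. We also decide when the cuspidal Hecke algebra is Gorenstein or a complete intersection, and we show that its rank is at least exponential in $[F:\Q]$ for a positive proportion of levels.
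\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $F$ be a totally real field of degree $d$, let $p\geq5$ be a prime, and let $\n\nmid p$ be a prime of $F$ of norm $N$. For $F=\Q$, Mazur proved that the $p$-adic Eisenstein Hecke algebra of weight $2$ and level $\Gamma_0(N)$ is monogenic, and he asked about its rank \cite{Mazur}. His question has been studied in \cite{Merel,CE,WWE20,Lecouturier,LMPa}. Calegari--Emerton \cite{CE} and Wake--Wang-Erickson \cite{WWE20} identified this algebra with a deformation ring, and Lang, M\"uller and Palvannan \cite{LMPb} deduced from that identification integral modularity theorems at levels $\Gamma_1(N)$, $\Gamma_0(N^2)$ and $\Gamma_1(N^2)$. This paper asks what becomes of Mazur's structure theorem and of integral modularity when $\Q$ is replaced by $F$. We give the answer for every $F$, every $\n$, and every $p\geq 5$ outside the finite set excluded by the following hypothesis:
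\begin{equation}\label{hyp}
p\text{ divides neither the discriminant of }F\text{, nor its class number }h_F\text{, nor }\zeta_F(-1).
\end{equation}
It turns out that $\Q$ is the only field over which the modularity theorem holds at all prime levels.

Let $\TT$ be the Eisenstein localization of the $p$-adic Hecke algebra of Hilbert modular forms of parallel weight $2$ and level $\Gamma_0(\n)$. Let $\TT^0$ be its cuspidal quotient and $\II^0\subset\TT^0$ the Eisenstein ideal. Let $R$ be the ring parametrizing pseudodeformations of $\omega\oplus1$ that have cyclotomic determinant and are finite flat above $p$, unramified-or-Steinberg at $\n$, and unramified elsewhere. Precise definitions are in Sections \ref{sec:def} and \ref{sec:hecke}. One has $\TT^0=0$ unless $N\equiv\pm1\bmod p$ (Lemma \ref{lem:noold}). We assume this congruence and put
\[
s\coloneqq\ord_p(N^2-1),\qquad n\coloneqq\begin{cases}d&\text{if }N\equiv1\bmod p,\\ d-1&\text{if }N\equiv-1\bmod p.\end{cases}
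\]
In Definition \ref{def:Theta} we attach to $\n$ an alternating $n\times n$ matrix $\Theta_\n$ over $\F_p$. Its entries record the Frobenius of $\n$ in Kummer and Heisenberg extensions built from the units of $F$. Let $m$ be the dimension of its kernel, so that $m\equiv n\bmod 2$. We give the Pfaffian the value $0$ in odd size and $1$ in size zero.

\begin{theoremA}\label{thmA:pres}
Let $P=\Z_p[[Z_1,\dots,Z_m]]$, and let $Z$ be the column vector of the variables. There are an alternating $m\times m$ matrix $M$ with entries in the maximal ideal of $P$, and an element $H\in P$ with $H(0)=1-N^2$, such that
\[
R\cong P/(MZ,\ HZ)\qquad\text{and}\qquad \TT^0\cong P/(MZ,\ H,\ \Pf M).
\]
The isomorphisms are compatible with the natural map $R\to\TT^0$, and the $Z_i$ generate $\II^0$.
\end{theoremA}

For $F=\Q$ and $N\equiv1\bmod p$ we have $m=1$ and $M=0$, and Theorem \ref{thmA:pres} returns Mazur's description of $\TT^0$. In general the Pfaffian is a relation on cusp forms that the deformation ring does not see.

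\begin{theoremA}\label{thmA:mod}
The ring $R$ is finite over $\Z_p$, and the natural map $R\to\TT$ is surjective.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $n$ is odd, then $R\cong\TT$ and $\TT^0/\II^0\cong\Z/p^s\Z$.
\item If $n$ is even, then the kernel of $R\to\TT$ is isomorphic to the finite cyclic group $\TT^0/\II^0$. It is nonzero exactly when $\TT^0\neq0$, that is, when $m>0$.
\end{enumerate}
\end{theoremA}

Thus for even $n$ integral modularity fails as soon as there is a cusp form. For example, if $d=2$ and $N\equiv1\bmod p$, it fails exactly when the fundamental unit is a $p$-th power modulo $\n$. This is the case for $F=\Q(\sqrt2)$, $p=5$ and $\n=(11)$.

The integer $m$ also controls the singularity and the size of $\TT^0$, and its distribution can be computed.

\begin{theoremA}\label{thmA:structure}
Suppose that $m\geq1$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
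\item If $m\leq2$, then $\TT^0$ is a complete intersection. If $m\geq4$ is even, it is Gorenstein but not a complete intersection. If $m\geq3$ is odd, it has Cohen--Macaulay type $2$.
\item We have $\rk_{\Z_p}\TT^0\geq\frac13\bigl(2^m-(-1)^m\bigr)$.
\end{enumerate}
\end{theoremA}

\begin{propositionA}\label{propA:density}
Fix a sign. As $\n$ runs over the primes with $N\equiv\pm1\bmod p$, the matrix $\Theta_\n$ is equidistributed among all alternating $n\times n$ matrices over $\F_p$. In particular, every $m$ with $0\le m\leq n$ and $m\equiv n\bmod2$ occurs for a set of primes of positive density.
\end{propositionA}

Consequently, if $F\neq\Q$ then $R\not\cong\TT$ for a positive proportion of prime levels. Moreover $\rk_{\Z_p}\TT^0\geq(2^d-1)/3$ for a proportion at least $p^{-d(d-1)/2}$ of the primes with $N\equiv1\bmod p$. So the rank at prime level is unbounded when $F$ and $p$ are allowed to vary. We do not determine the rank exactly, and we prove nothing new about its size for $F=\Q$.

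The proof has two parts. First we allow ramification at $m$ auxiliary primes. Each of them contributes a relation $Y_iZ_i=0$, where $Y_i=0$ means ``unramified'' and $Z_i=0$ means ``Steinberg''. Because the residual representation is Eisenstein, its adjoint has $\mu_p$ as a quotient. The reciprocity law for the Brauer group then gives a dependence $\sum Y_iZ_i=0$ among the relations, which forces $Y=MZ$ with $M$ alternating. Second, we start at the level where all the auxiliary primes are Steinberg, where there are no cusp forms, and remove the primes one at a time. Component groups of Shimura curves give a length formula at each step. It contains a correction $\pm s$ from Eichler's mass formula, and the Pfaffian accounts for exactly this correction. Nakayama's lemma finishes the step. There is no patching and no appeal to Leopoldt's conjecture.

Several ingredients have earlier sources. The auxiliary primes are those of Ramakrishna \cite{Ram}. Khare \cite{Khare} used them, with the method of Ribet and Takahashi \cite{RT}, to prove $R=\TT$ without patching in the residually irreducible case. For odd $n$, the existence of a congruence follows from the mass formula as in the work of Martin \cite{Martin}; see \cite{FR} for other Hilbert Eisenstein congruences. Over $\Q$ at squarefree level, Ribet and Yoo \cite{Yoo} found a dependence on the parity of the number of primes, and non-Gorenstein Hecke algebras appear in \cite{WWE21}. The generic forms of the ideals in Theorem \ref{thmA:pres} are due to Huneke--Ulrich \cite{HU} and were studied by Kustin \cite{Kustin}. Residually reducible modularity lifting theorems, which concern the points of $R$ in characteristic zero, go back to Skinner and Wiles \cite{SW}. The recent ones of Dotto and Thorne \cite{DT} also add Steinberg primes and then remove them using the action of a Cayley--Hamilton algebra on the cohomology of a Shimura curve. The new content here is the integral structure of $R$ and $\TT$.

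\subsection{Leitfaden}
Section \ref{sec:selmer} defines $\Theta_\n$, proves Proposition \ref{propA:density}, interprets $m$ as the dimension of a Selmer group, and chooses the auxiliary primes. Section \ref{sec:def} establishes the presentation of $R$. Section \ref{sec:hecke} introduces the Hecke algebras and proves the length formula. Section \ref{sec:boot} combines the two and proves Theorems \ref{thmA:pres}, \ref{thmA:mod} and \ref{thmA:structure}.

\subsection{Notation}
We assume \eqref{hyp} throughout. Let $\varepsilon$ be the $p$-adic cyclotomic character of $G_F$ and $\omega$ its reduction. Since $p$ is unramified in $F$, the character $\omega$ has order $p-1\geq 4$, even on the inertia groups above $p$. For a finite place $v$, write $q_v$ for its norm and $G_v\supset I_v$ for a decomposition and an inertia group. If $v\nmid p$, fix an arithmetic Frobenius $\phi_v\in G_v$ and an element $\sigma_v$ generating the maximal pro-$p$ quotient of $I_v$. Put $\phi=\phi_\n$ and $\sigma=\sigma_\n$.

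A prime $\fl\neq\n$ is \emph{auxiliary} if $q_\fl\not\equiv0,\pm1\bmod p$. The letter $Q$ denotes a finite set of auxiliary primes, and $S$ is the union of $Q$ with the places dividing $p\n\infty$. We write $G_{F,S}$ and $G_{F,p}$ for the Galois groups of the maximal extensions unramified outside $S$ and outside $p\infty$. The coboundary on cochains is $\partial$, and $\len$ is the length of a $\Z_p$-module.

By Raynaud \cite{Raynaud}, for $v\mid p$ the generic fiber identifies the finite flat $p$-group schemes over $\OO_v$ with a full subcategory of the $G_v$-modules that is closed under subquotients, compatibly with exact sequences. We use two consequences.
\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item\label{F1} If $X,X'$ have trivial action, a finite flat extension $0\to X'\to\,\cdot\,\to X(1)\to0$ is split by the connected component.
\item\label{F2} The class of a finite flat extension of $\F_p$ by $\F_p(1)\oplus\F_p$ lies in
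\[
H^1_{\mathrm{fppf}}(\OO_v,\mu_p\oplus\Z/p\Z)=\OO_v^\times/\OO_v^{\times p}\oplus H^1_{\mathrm{ur}}(G_v,\F_p).
\]
\end{enumerate}

\section{Selmer groups}\label{sec:selmer}
In this section we construct a nonsplit residual representation and compute its Selmer group. For Poitou--Tate duality and the Greenberg--Wiles formula we refer to \cite[\S\S 8.6--8.7]{NSW}.

\subsection{The residual representation}
By Tate \cite{Tate}, $H^2(G_{F,p},\F_p(2))\cong K_2(\OO_F)/p$. This group is zero by \eqref{hyp} and the odd part of the Birch--Tate conjecture, proved by Wiles \cite{Wiles}. The module $\F_p(2)$ is nontrivial and totally even, so the Euler characteristic formula gives
\begin{equation}\label{eq:vanish}
H^i(G_{F,p},\F_p(2))=0\quad\text{for all }i.
\end{equation}
The next lemma needs no assumption on $N$.

\begin{lemma}\label{lem:ext}
Let $X$ be a finite abelian $p$-group with trivial action. Evaluation at $\sigma$ identifies the group of classes in $H^1(G_{F,S},X(-1))$ that vanish at all $v\mid p$ with $X[N^2-1]$.
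\end{lemma}

\begin{proof}
The Cartier dual $X^\vee(2)$ has no $G_{F,p}$-cohomology, by \eqref{eq:vanish}. Consider
\[
H^1(G_{F,S},X(-1))\to\bigoplus_{v\mid p}H^1(G_v,X(-1))\oplus\bigoplus_{v\in Q\cup\{\n\}}\Hom(I_v,X(-1))^{G_v}.
\]
Its kernel is dual to a subgroup of $H^2(G_{F,p},X^\vee(2))$, and its cokernel embeds in the dual of $H^1(G_{F,p},X^\vee(2))$. So it is bijective. Finally $\Hom(I_v,X(-1))^{G_v}=X[q_v^2-1]$, which vanishes for $v\in Q$.
\end{proof}

Let $c\colon G_F\to\F_p(-1)$ be a cocycle given by Lemma \ref{lem:ext} for $Q=\emptyset$, with $c(\sigma)=1$. Let $W=\F_pe_1\oplus\F_pe_2$ carry the representation
\[
\bar\rho=\begin{pmatrix}\omega&0\\ \omega c&1\end{pmatrix}.
\]
It is nonsplit, and $W|_{G_v}\cong\F_p(1)\oplus\F_p$ for $v\mid p$. A cocycle with values in $W$ is a pair $(\beta,\delta)$, where $\beta$ is a cocycle with values in $\F_p(1)$ and $\partial\delta=-c\cup\beta$.

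Let $\Sel(W)\subset H^1(G_F,W)$ consist of the classes that vanish on $I_v$ for all $v\nmid p$ and lie in the subspace \ref{F2} for $v\mid p$. These local conditions are isotropic for the pairing induced by $\det\colon W\times W\to\F_p(1)$. Since $W^{I_\n}=(\sigma-1)W=\F_pe_2$, the condition at $\n$ holds if $\beta(\sigma)=0$, and it implies that $\beta$ is trivial in $H^1(G_\n,\F_p(1))$.

\subsection{The matrix \texorpdfstring{$\Theta_\n$}{Theta}}
Let $u_1,\dots,u_{d-1}\colon G_{F,p}\to\F_p(1)$ be Kummer cocycles of a basis of $\OO_F^\times/\OO_F^{\times p}$. By \eqref{eq:vanish} there are cochains $\theta_{ij}=-\theta_{ji}\colon G_{F,p}\to\F_p(2)$ with
\begin{equation}\label{eq:theta}
\theta_{ij}(gh)=\theta_{ij}(g)+\omega(g)^2\theta_{ij}(h)+\tfrac12\omega(g)\bigl(u_i(g)u_j(h)-u_j(g)u_i(h)\bigr).
\end{equation}
They are unique up to adding multiples of $\omega^2-1$, which vanishes at $\phi$.

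\begin{definition}\label{def:Theta}
Put
\[
\Theta_\n\coloneqq\begin{pmatrix}(\theta_{ij}(\phi))&(u_i(\phi))\\ -(u_j(\phi))&0\end{pmatrix}\ \text{ if }N\equiv1\bmod p,\qquad \Theta_\n\coloneqq(\theta_{ij}(\phi))\ \text{ if }N\equiv-1\bmod p,
\]
and let $m\coloneqq\dim\ker\Theta_\n$.
\end{definition}

Proposition \ref{prop:selmer} below shows that $m$ does not depend on the choices. The matrix itself depends on the choice of $\phi$ in its conjugacy class, and equidistribution is meant in the usual sense for conjugacy classes.

\begin{proof}[Proof of Proposition \ref{propA:density}]
By \eqref{eq:theta}, the map $g\mapsto(\omega(g),u_i(g),\theta_{ij}(g))$ is a homomorphism to a group with underlying set $\F_p^\times\times\F_p^{d-1}\times\bigwedge^2\F_p^{d-1}$. The subgroup $\omega=1$ is a $p$-group whose commutator subgroup is the last factor. By Kummer theory $G_{F(\zeta_p)}$ maps onto its abelianization, hence onto all of it. So the homomorphism is surjective, and the Chebotarev density theorem applies.
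\end{proof}

\begin{proposition}\label{prop:selmer}
We have $\dim\Sel(W)=m$.
\end{proposition}

\begin{proof}
Identify $\OO_F^\times/\OO_F^{\times p}$ with the span of the $u_i$, and extend $\theta$ bilinearly. Suppose that $N\equiv-1\bmod p$. Conjugating $\phi$ by $g\in G_{F(\zeta_p)}$ adds $2u_i(g)$ to $u_i(\phi)$ and, by \eqref{eq:theta}, leaves $\theta_{ij}(\phi)$ unchanged. So in this case we may assume that all $u_i(\phi)$ vanish. Then in both cases $U\coloneqq\{u: u|_{G_\n}=0\}$ is the space of units that are $p$-th powers in $F_\n$.

If $(\beta,\delta)\in\Sel(W)$, then the class of $\beta$ lies in $U$, because $p\nmid h_F$. The kernel of $\Sel(W)\to U$ consists of the homomorphisms $G_F\to\F_p$ unramified outside $\n$. By class field theory its dimension $\eta$ is $1$ if $N\equiv1\bmod p$ and all $u_i(\phi)$ vanish, and is $0$ otherwise. Linear algebra shows that $m-\eta$ is the dimension of the radical of the form $\theta_{u,w}(\phi)$ on $U$. It remains to show that this radical is the image of $\Sel(W)$.

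Let $u\in U$. For each finite $v\neq\n$ we choose a cochain $\delta_v$ on $G_v$ such that $(u,\delta_v)$ is a cocycle satisfying the local condition. For $v\nmid p$ take $\delta_v$ unramified. For $v\mid p$ write $c|_{G_v}=\partial t_v$ and take $\delta_v=-t_v\cup u$. In particular $c\cup u$ is everywhere locally trivial. Since $H^2(G_F,\F_p)$ satisfies the Hasse principle, there is a global cochain $\delta$ with $\partial\delta=-c\cup u$.

Each $\chi_v=\delta-\delta_v$ is a character of $G_v$. The class $u$ lifts to $\Sel(W)$ if and only if some character of $G_F$ agrees with $\chi_v$ on $I_v$ for all $v\neq\n$. As $p\nmid h_F$, class field theory shows that this is equivalent to
\begin{equation}\label{eq:lift}
\sum_{v\neq\n}\inv_v(\chi_v\cup w)=0\quad\text{for all }w\in U.
\end{equation}
Put $\kappa=\theta_{u,w}+\frac12uw$, so that $\partial\kappa=-u\cup w$. Then $\delta\cup w+c\cup\kappa$ is a global $2$-cocycle with values in $\F_p(1)$. For $v\neq\n$, the cocycle $\delta_v\cup w+c\cup\kappa$ is either unramified or equal to $\partial(t_v\cup\kappa)$, so the global cocycle has invariant $\inv_v(\chi_v\cup w)$. On $G_\n$ we have $w=0$, and $\kappa$ is an unramified homomorphism while $c$ is ramified. So the invariant at $\n$ is a nonzero multiple of $\kappa(\phi)=\theta_{u,w}(\phi)$. The invariants sum to zero, and hence \eqref{eq:lift} says that $u$ is in the radical.
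\end{proof}

\subsection{Auxiliary primes}
For an auxiliary prime $\fl$, the space $H^1(G_\fl,W)$ has dimension $2$, and its unramified subspace is the line $W/(\phi_\fl-1)W$.

\begin{lemma}\label{lem:aux}
There is a set $Q=\{\fl_1,\dots,\fl_m\}$ of auxiliary primes such that:
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item the map $\Sel(W)\to\bigoplus_{\fl\in Q}W/(\phi_\fl-1)W$ is an isomorphism;
\item a nonzero homomorphism $G_F\to\F_p$ unramified outside $\n$ is nonzero on $\phi_\fl$ for every $\fl\in Q$;
\item a class in $H^1(G_F,W)$ that satisfies the Selmer conditions outside $Q$ lies in $\Sel(W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be the splitting field of $W$, so that $\Gal(L/F)=\langle\sigma\rangle\rtimes\F_p^\times$. The group $\F_p^\times$ acts on $H^1(\langle\sigma\rangle,W)=\Hom(\langle\sigma\rangle,W/\F_pe_2)$ by $\omega^2\neq1$. Hence $H^1(\Gal(L/F),W)=0$. For a nonzero class $\xi\in\Sel(W)$, the set $\xi(G_L)$ is therefore a nonzero submodule of $W$, and so contains $e_2$.

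Fix $g\in G_F$ with $\omega(g)\neq\pm1$. Since $e_2\notin(g-1)W$, the elements $h\in G_L$ with $\xi(hg)\in(g-1)W$ form a coset of a subgroup of index $p$. There is at most one homomorphism $\delta$ as in (ii), up to scalars, and the $h$ with $\delta(hg)=0$ form another such coset. Two such cosets do not cover $G_L$. By the Chebotarev density theorem there is an auxiliary prime that satisfies (ii) and at which $\xi$ is nonzero. Repeating this $m$ times gives (i) and (ii).

The classes in (iii) have isotropic image in $\bigoplus_{\fl\in Q}H^1(G_\fl,W)$, by global reciprocity. By (i) this image contains the unramified subspace, which has half the dimension. So the two are equal.
\end{proof}

We fix such a set $Q$ from now on. Its ordering is arbitrary.

\section{Deformation rings}\label{sec:def}
In this section we prove the first isomorphism of Theorem \ref{thmA:pres}. We use Chenevier's pseudorepresentations \cite{Chenevier} and the finite flat condition of Wake and Wang-Erickson \cite{WWE19}.

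\begin{definition}
Let $R_Q$ be the universal ring for pseudodeformations $D$ of $\omega\oplus1$ on $G_{F,S}$ such that:
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $D$ is finite flat at every $v\mid p$;
\item $\det(D)=\varepsilon$;
\item $\tr(D)(gh)=\tr(D)(g)$ for all $g\in G_\n$ and $h\in I_\n$.
\end{enumerate}
Let $R\coloneqq R_\emptyset$. It is a quotient of $R_Q$.
\end{definition}

Let $\m$ be the maximal ideal of $R_Q$, and let $\II$ be the ideal generated by all $\tr(D)(g)-1-\varepsilon(g)$. Then $R_Q/\II=\Z_p$. The ideal $\II$ contains the elements
\[
z_i\coloneqq\tr(D)(\phi_{\fl_i})-1-q_{\fl_i},\qquad y_i\coloneqq\tr(D)(\sigma_{\fl_i}\sigma)-2.
\]

\subsection{Generators}
Let $\rho\colon G_{F,S}\to E^\times$ be the universal finite flat Cayley--Hamilton representation over $R_Q$ \cite[\S\S2.5, 2.6, 5.2]{WWE19}. The algebra $E$ is a quotient of $R_Q[G_{F,S}]$ and is finite over $R_Q$. Its finite quotients are finite flat above $p$. It acts on every finite flat representation of rank $2$ whose pseudorepresentation comes from $R_Q$.

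Choose $\tau\in G_{F,S}$ with $\omega(\tau)\neq1$, and change $c$ by a coboundary so that $c(\tau)=0$. We are free to vary $\tau$ later. The two spectral idempotents of $\rho(\tau)$ make $E$ a generalized matrix algebra \cite[\S1.4]{BC}, \cite[Theorem 2.22]{Chenevier}:
\[
E=\begin{pmatrix}R_Q&B\\ C&R_Q\end{pmatrix},\qquad\rho=(\rho_{ij}).
\]
The diagonal entries can be written in terms of traces. Hence $\rho_{11}\equiv\varepsilon$ and $\rho_{22}\equiv1$ modulo $\II$, and $BC\subset\II$. Expanding $\det(\rho(g)-1)$ gives
\begin{equation}\label{eq:trace}
\tr\rho(g)-1-\varepsilon(g)=\rho_{12}(g)\rho_{21}(g)-(\rho_{11}(g)-1)(\rho_{22}(g)-1).
\end{equation}
For $v\nmid p$, the group $\rho(I_v)$ is pro-$p$, so $\rho(\phi_v\sigma_v\phi_v^{-1})=\rho(\sigma_v)^{q_v}$. The element $\nu\coloneqq\rho(\sigma)-1$ has trace and determinant zero. We write
\[
\nu=\begin{pmatrix}a&b\\ \gamma&-a\end{pmatrix},\qquad a\in\II,\quad b\gamma=-a^2,\quad\nu^2=0.
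\]

\begin{lemma}\label{lem:C}
We have $\rho_{21}(g)\equiv\omega(g)c(g)\gamma\bmod\m C$ for all $g$. In particular $C=R_Q\gamma$.
\end{lemma}

\begin{proof}
The first column of $E/\m E$ is a finite flat extension of $\F_p(1)$ by the trivial module $C/\m C$, with cocycle $\omega^{-1}\rho_{21}$. By \ref{F1} and Lemma \ref{lem:ext} this cocycle is cohomologous to $c\gamma$. Both vanish at $\tau$, so they are equal. The $\rho_{21}(g)$ generate $C$, and Nakayama's lemma gives the last claim.
\end{proof}

For an $R_Q$-linear map $\lambda\colon\II\to\F_p$, define $\xi_\lambda=(\beta_\lambda,\delta_\lambda)\colon G_{F,S}\to W$ by
\[
\beta_\lambda(g)=\lambda(\rho_{12}(g)\gamma),\qquad\delta_\lambda(g)=\lambda(\rho_{22}(g)-1).
\]

\begin{lemma}\label{lem:tangent}
The map $\lambda\mapsto[\xi_\lambda]$ is an injection into $\Sel(W)$. The class of $\xi_\lambda$ vanishes at $\fl_i$ if and only if $\lambda(z_i)=0$.
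\end{lemma}

\begin{proof}
The second column of $E$ is an extension of the trivial module $\Z_p$ by $B\oplus\II$. By Lemma \ref{lem:C}, the map $B\oplus\II\to W$ given by $(x,t)\mapsto(\lambda(x\gamma),\lambda(t))$ is equivariant. Pushing out along it and reducing modulo $p$, we get a finite flat extension of $\F_p$ by $W$ with cocycle $\xi_\lambda$. So the conditions above $p$ hold by \ref{F2}. The condition at $\n$ holds because $\beta_\lambda(\sigma)=\lambda(-a^2)=0$. By Lemma \ref{lem:aux}(iii), the class lies in $\Sel(W)$.

If $\xi_\lambda$ is the coboundary of a vector, then that vector lies in $\F_pe_2$, since $\beta_\lambda(\tau)=0$. Hence $\xi_\lambda=0$, and $\lambda=0$ by \eqref{eq:trace}. Finally, \eqref{eq:trace} shows that $\lambda(z_i)$ is the value of $\omega c\beta_\lambda-(\omega-1)\delta_\lambda$ at $\phi_{\fl_i}$. This vanishes exactly when $\xi_\lambda(\phi_{\fl_i})\in(\phi_{\fl_i}-1)W$.
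\end{proof}

\begin{corollary}\label{cor:gens}
We have $\II=(z_1,\dots,z_m)=BC+(a)$, and $\II=BC+(z_i)$ for each $i$.
\end{corollary}

\begin{proof}
By Nakayama's lemma it suffices to show that a map $\lambda$ killing one of these ideals is zero. For the first ideal, use Lemmas \ref{lem:tangent} and \ref{lem:aux}(i). If $\lambda(BC)=0$, then $\beta_\lambda=0$ and $\delta_\lambda$ is a homomorphism unramified outside $\n$. If also $\lambda(a)=0$, then $\delta_\lambda$ is everywhere unramified, hence zero. If instead $\lambda(z_i)=0$, then $\delta_\lambda=0$ by Lemma \ref{lem:aux}(ii).
\end{proof}

\subsection{Local relations}

\begin{lemma}\label{lem:local}
\leavevmode
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item There is $h\in R_Q$ with $h\equiv1-N^2\bmod\II$ such that $h\gamma=0$ and $h\II=0$.
\item Take $\tau=\phi_{\fl_i}$. Then $\rho(\sigma_{\fl_i})=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ with $z_ix=0$ and $x\gamma=y_i$. In particular $y_iz_i=0$.
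\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $\rho(\phi)=\left(\begin{smallmatrix}\alpha&*\\ t\gamma&\alpha'\end{smallmatrix}\right)$, and put $h=\alpha'+ta-N(\alpha-ta)$. We have $\rho(\phi)\nu=N\nu\rho(\phi)$, and the lower left entries give $h\gamma=0$. The matrix $\rho(\phi)\nu$ has trace zero and lower right entry $-a(\alpha'+ta)$. The upper left entry of $\nu\rho(\phi)$ is $a(\alpha-ta)$. So the upper left entries give $ha=0$. Now $h\II=0$ by Corollary \ref{cor:gens}.

(ii) Put $q=q_{\fl_i}$ and $X=\rho(\sigma_{\fl_i})$. We have $\rho(\tau)=\mathrm{diag}(q/\alpha,\alpha)$ with $\alpha\equiv1\bmod\m$, and $\rho(\tau)X\rho(\tau)^{-1}=X^q$. By the Cayley--Hamilton identity, $X^q=tX+t'$ with scalars $t,t'$ and $t\equiv q\bmod\m$. The lower left entries give $(\alpha^2/q-t)X_{21}=0$, so $X_{21}=0$ since $q^2\not\equiv1$. The diagonal entries lie in $1+\m$ and satisfy $X_{jj}^{q-1}=1$, so they equal $1$. The relation is now equivalent to $(\alpha-1)X_{12}=0$, and $z_i=(\alpha-1)(1-q/\alpha)$ is a unit multiple of $\alpha-1$. Lastly $y_i=\tr((X-1)\nu)=X_{12}\gamma$.
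\end{proof}

The proof of (ii) applies equally to any lift of $\bar\rho|_{G_{\fl_i}}$ with determinant $\varepsilon$. Up to conjugation, such lifts are given by the pairs $(x,\alpha)$ with $(\alpha-1)x=0$.

\subsection{The presentation}
Let $A_Q$ be the universal ring for deformations of the representation $\bar\rho$ of $G_{F,S}$ that have determinant $\varepsilon$, are finite flat above $p$, and have trace $2$ at $\sigma$. The group $G_\n$ preserves the line fixed by $\sigma$ in such a deformation. So there is a natural map $R_Q\to A_Q$. The image of $\gamma$ in $M_2(A_Q)$ has a unit entry, and hence $h$ maps to zero.

\begin{lemma}\label{lem:A}
We have $A_Q/\II A_Q=\Z/p^s\Z$, and $R_Q\to A_Q$ is surjective.
\end{lemma}

\begin{proof}
Let $X$ be an Artinian quotient of $A_Q/\II A_Q$. Choose a basis of the representation over $X$ in which $\tau$ is diagonal and $\sigma$ has lower left entry $1$. Since $BC\subset\II$, the representation has the form $\left(\begin{smallmatrix}\varepsilon&0\\ *&1\end{smallmatrix}\right)$. By \ref{F1} and Lemma \ref{lem:ext}, a deformation of this form exists over an Artinian ring exactly when $p^s$ kills the ring, and it is then unique. This gives the first claim. It follows that $\m$ generates the maximal ideal of $A_Q$, which gives the second.
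\end{proof}

Let $P=\Z_p[[Z_1,\dots,Z_m]]$, with maximal ideal $\m_P$, and put $\fz=(Z_1,\dots,Z_m)$. By Corollary \ref{cor:gens}, $Z_i\mapsto z_i$ defines a surjection $P\to R_Q$. Choose lifts $Y_i\in\fz$ of $y_i$ and $H\in P$ of $h$, and let $J=\ker(P\to A_Q)$.

\begin{proposition}\label{prop:syzygy}
We have $J=(Y_1Z_1,\dots,Y_mZ_m,H)$. Moreover there are $\mu_1,\dots,\mu_m\in\Z_p^\times$ with $\sum_i\mu_iY_iZ_i\in\m_PJ$.
\end{proposition}

\begin{proof}
Let $\ad^0$ be the trace zero adjoint of $\bar\rho$. It has the filtration $\F_p(-1),\F_p,\F_p(1)$, and the upper right entry defines the quotient map $\mathrm{pr}\colon\ad^0\to\F_p(1)$. We have $h^0(G_F,\ad^0)=0$ and $h^0(G_F,\ad^0(1))=1$.

Let $L_v\subset H^1(G_v,\ad^0)$ be the tangent space of the local condition at $v\in S$. The conditions above $p$ and at $\n$ are formally smooth \cite[\S\S2.4.1, 2.4.4]{CHT}. The number $\dim L_v-h^0(G_v,\ad^0)$ equals $[F_v:\Q_p]$ above $p$, $0$ at $\n$, and $-1$ at each real place. At $v\in Q$ there is no condition, and it equals $1$. If $t$ is the dimension of the tangent space of $A_Q/p$, the Greenberg--Wiles formula shows that the dual Selmer group has dimension $t-m+1$.

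We count relations in the standard way (compare \cite{Bockle}). Each $\lambda\in\Hom(J/\m_PJ,\F_p)$ defines a small extension of $A_Q$. Let $o(\lambda)\in H^2(G_{F,S},\ad^0)$ be the obstruction to lifting the universal representation to it. This class is linear in $\lambda$ and locally trivial outside $Q$. By the description of the local lifts after Lemma \ref{lem:local}, it is trivial at $\fl_i$ if and only if $\lambda(Y_iZ_i)=0$. Here we use that changing the lifts of $y_i$ and $z_i$ by elements of $J$ changes their product by an element of $\m_PJ$.

Let $V$ be the space of $\lambda$ that kill all $Y_iZ_i$. For $\lambda\in V$, the class $o(\lambda)$ is everywhere locally trivial. If it is zero, the obstruction to meeting the local conditions lies in the cokernel of $H^1(G_{F,S},\ad^0)\to\bigoplus_vH^1(G_v,\ad^0)/L_v$, and is again linear in $\lambda$. By Poitou--Tate duality, the dimensions of these two obstruction spaces add up to $t-m+1$. If both obstructions vanish, the small extension splits, and so $\lambda$ is the restriction of a $\Z_p$-derivation $P\to\F_p$. These restrictions form a space of dimension $m-t$. Thus $\dim V\leq1$, and $J=(Y_1Z_1,\dots,Y_mZ_m,H')$ for some $H'$. By Lemma \ref{lem:A}, $H'(0)$ has valuation $s$. So does $H(0)$, and $H\in J$. Hence we may take $H'=H$.

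Now let $\lambda$ be arbitrary. At $\fl_i$ the map $\mathrm{pr}$ induces an isomorphism on $H^2$, because $q_{\fl_i}^2\not\equiv1$. The linear forms $\lambda\mapsto\inv_{\fl_i}(\mathrm{pr}\,o(\lambda))$ and $\lambda\mapsto\lambda(Y_iZ_i)$ therefore have the same kernel, and the first is a unit $\mu_i$ times the second. The local invariants of the Brauer class $\mathrm{pr}\,o(\lambda)$ sum to zero. So every $\lambda$ kills $\sum\mu_iY_iZ_i$.
\end{proof}

\begin{theorem}\label{thm:R}
There is an alternating $m\times m$ matrix $M$ with entries in $\m_P$ such that $(MZ)_i$ maps to a unit multiple of $y_i$ in $R_Q$. Moreover $R\cong P/(MZ,HZ)$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:syzygy} there is a relation $\sum\mu_i'Y_iZ_i=gH$ with $\mu_i'\in P^\times$. Since $H(0)\neq0$, the element $H$ is a nonzerodivisor modulo $\fz$ and modulo $\fz^2$. So $g=\sum g_iZ_i$ with $g_i\in\fz$. Put $Y_i'=\mu_i'Y_i-g_iH$. As $h\II=0$, it maps to a unit multiple of $y_i$. We have $\sum Y_i'Z_i=0$ in $P$, so the exactness of the Koszul complex gives $Y'=MZ$ with $M$ alternating.

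The kernel of $P\to R_Q$ lies in $J\cap\fz=(Y_1Z_1,\dots,Y_mZ_m)+H\fz\subset\m_P\fz$. So the $z_i$ form a basis of $\II/\m\II$. Taking $\tau=\phi_{\fl_i}$, we have $\lambda(y_i)=\beta_\lambda(\sigma_{\fl_i})=0$ for every $\lambda\colon\II\to\F_p$, since $\xi_\lambda$ is unramified at $\fl_i$. Hence $y_i\in\m\II$, and $M$ has entries in $\m_P$.

The kernel of $P\to R$ contains $MZ$ and $HZ$. Conversely, the representation over $A_Q/(y_1,\dots,y_m)=P/(MZ,H)$ is unramified at $Q$ by Lemma \ref{lem:local}(ii). So this ring is a quotient of $R$, and so is $P/\fz$. Since $(MZ,H)\cap\fz=(MZ,HZ)$, the theorem follows.
\end{proof}

For $0\leq k\leq m$, let $P_k=P/(Z_{k+1},\dots,Z_m)$, and let $M_k$ be the upper left $k\times k$ block of $M$, viewed over $P_k$. Writing $Z$ also for $(Z_1,\dots,Z_k)^t$, we put
\[
A_k\coloneqq P_k/(M_kZ,H),\qquad\pi_k\coloneqq\Pf M_k.
\]
For even $k$ there is an alternating matrix $M_k^*$ with $M_k^*M_k=\pi_k\cdot1$. Hence $\pi_k\fz=0$ in $A_k$. We now rescale $y_i$ by a unit so that it is the image of $(MZ)_i$. Then
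\begin{equation}\label{eq:link}
A_k/(z_k)=A_{k-1}/(y_k),\qquad A_k/\fz A_k=\Z/p^s\Z.
\end{equation}

\section{Hecke algebras}\label{sec:hecke}
In this section we map $A_k$ onto a Hecke algebra $\TT_k$ and prove the automorphic counterpart of \eqref{eq:link}.

\subsection{The map from \texorpdfstring{$R$ to $\TT$}{R to T}}
All Hilbert modular forms have parallel weight $2$, trivial central character and coefficients in $\overline\Q_p$. We call an eigenform \emph{Eisenstein modulo $p$} if its $T_v$-eigenvalue is congruent to $1+q_v$ for almost all $v$.

Let $f$ be a cuspidal newform of squarefree level prime to $p$. Its Galois representation $\rho_f$ is irreducible, has determinant $\varepsilon$, and has trace $a_v(f)$ at $\phi_v$ for good $v$. At a prime $v$ of the level, $\rho_f|_{G_v}$ is a ramified extension of $\chi$ by $\chi\varepsilon$, with $\chi$ unramified and $\chi^2=1$ \cite{CarayolH,Taylor}. Above $p$ it is crystalline with Hodge--Tate weights $0$ and $1$ \cite{Skinner}, hence finite flat.

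\begin{lemma}\label{lem:noold}
Make no assumption on $N$. If a cuspidal newform of level dividing $\n\fl_1\cdots\fl_m$ is Eisenstein modulo $p$, then $\n$ divides its level and $N\equiv\pm1\bmod p$.
\end{lemma}

\begin{proof}
By Ribet's lemma, some lattice in $\rho_f$ reduces to a nonsplit extension of $\omega$ by $1$. Apply \ref{F1} and Lemma \ref{lem:ext}.
\end{proof}

Let $\mathcal F_k$ be the set of cuspidal newforms of level $\n\fl_{k+1}\cdots\fl_m$ that are Eisenstein modulo $p$. Each defines a homomorphism $R_Q\to\overline\Z_p$. Let $\TT_k$ be the image of $R_Q$ in $\prod_{f\in\mathcal F_k}\overline\Z_p$. It is reduced, free of finite rank over $\Z_p$, and generated by the Hecke operators.

Let $\TT$ be the $\Z_p$-algebra generated by the $T_v$, for $v\nmid p\n$, on the forms of level $\Gamma_0(\n)$, localized at the ideal generated by $p$ and all $T_v-1-q_v$. By \eqref{hyp} its only noncuspidal eigensystem is $T_v\mapsto1+q_v$, and by Lemma \ref{lem:noold} it sees no old cusp forms. Thus $\TT^0=\TT_m$, and $\TT$ is the image of $R$ in $\TT^0\times\Z_p$.

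\begin{lemma}\label{lem:surj}
The surjection $P\to\TT_k$ factors through $A_k/(\pi_k)$.
\end{lemma}

\begin{proof}
Let $f\in\mathcal F_k$. It kills $y_i$ for $i\leq k$, being unramified at $\fl_i$. For $i>k$ the character $\chi$ at $\fl_i$ is trivial, because $q_{\fl_i}\not\equiv-1\bmod p$, and so $f$ kills $z_i$. It does not kill $\II$, since $\rho_f$ is irreducible. As $h\II=0$, it kills $h$ and factors through $A_k$. As $\pi_k\fz=0$ in $A_k$, it kills $\pi_k$.
\end{proof}

\subsection{Component groups}\label{subsec:comp}
Let $D'$ be a totally definite quaternion algebra over $F$ of discriminant $\mathfrak d$, with an Eichler order $\OO'$ of squarefree level $\mathfrak c$. Put $\mathcal X=D'^\times\backslash\widehat D'^\times/\widehat F^\times\widehat\OO'^\times$. The order $w_x$ of the stabilizer of $x\in\mathcal X$ in $D'^\times/F^\times$ is prime to $p$, because $[F(\zeta_p):F]>2$. So $\sum_x w_x^{-1}f(x)g(x)$ is a perfect Hecke-equivariant pairing on the functions $\mathcal X\to\Z_p$.

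Let $\MM$ be the Eisenstein localization of this module, and let $\MM^0$ be the orthogonal complement of the constant function $\mathbf 1$. The only characters of the reduced norm that survive the localization are the constants. Hence $\MM^0$ accounts for the cusp forms under the Jacquet--Langlands correspondence. By Eichler's mass formula \cite[Chapter 26]{Voight} and \eqref{hyp},
\begin{equation}\label{eq:mass}
\mu\coloneqq\len\MM/(\Z_p\mathbf 1\oplus\MM^0)=\ord_p\langle\mathbf 1,\mathbf 1\rangle=\ord_p\Bigl(\prod_{v\mid\mathfrak d}(q_v-1)\prod_{v\mid\mathfrak c}(q_v+1)\Bigr).
\end{equation}

Now let $D$ be a quaternion division algebra split at exactly one real place, with an Eichler order $\OO$ of squarefree level. Let $V$ be the Eisenstein localization of the $p$-adic Tate module of the Jacobian of the Shimura curve of level $\widehat F^\times\widehat\OO^\times$. For $v\nmid p$ dividing the discriminant or the level, let $\Phi_v$ be the torsion subgroup of $V/(\sigma_v-1)V$. The curve is semistable at $v$. By Grothendieck \cite[\S\S11--12]{SGA}, $\Phi_v$ is the localization of the component group and is computed from the dual graph of the special fiber.

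Let $D'$ be obtained from $D$ by changing the invariants at $v$ and at the split real place. Let $\OO'$ be maximal at $v$ and agree with $\OO$ elsewhere. We use the following descriptions of the dual graph, due to \v Cerednik--Drinfeld in the first case and to Deligne--Rapoport and Carayol in the second; see \cite[\S3.1]{Rajaei} and \cite[\S1]{Nekovar}. The lengths of the edges are orders of stabilizers, hence prime to $p$.
\begin{enumerate}[label=(G\arabic*),leftmargin=*]
\item\label{G1} If $D$ is ramified at $v$, the graph is bipartite on two copies of $\mathcal X$, with adjacency operator $T_v$. So $\Phi_v$ is the torsion in the cokernel of the Laplacian $\left(\begin{smallmatrix}q_v+1&-T_v\\-T_v&q_v+1\end{smallmatrix}\right)$ on $\MM^2$. That is, it is the torsion subgroup of
\[
\MM/(T_v-q_v-1)\MM\ \oplus\ \MM/(T_v+q_v+1)\MM.
\]
\item\label{G2} If $D$ is split at $v$, each connected component of the graph has two vertices, and the set of edges is $\mathcal X$. So $\Phi_v$ is the discriminant group of $\MM^0$, which has length $\mu$.
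\end{enumerate}

\subsection{The length formula}

\begin{proposition}\label{prop:length}
Let $1\leq k\leq m$. Then $z_k$ is a nonzerodivisor in $\TT_k$, $y_k$ is a nonzerodivisor in $\TT_{k-1}$, and
\[
\len\TT_k/(z_k)=\len\TT_{k-1}/(y_k)+(-1)^{k-1}s.
\]
\end{proposition}

\begin{proof}
Put $\fl=\fl_k$. Let $D$ be ramified at all real places but one, at $\fl_k,\dots,\fl_m$, and also at $\n$ if $d+m-k$ is odd. Put $e=1$ if $D$ is ramified at $\n$ and $e=-1$ if not. Take $\OO$ maximal in the first case and of level $\n$ in the second. Since $m\equiv n\bmod2$, we have $N\equiv e\bmod p$ exactly when $k$ is odd. Therefore
\begin{equation}\label{eq:sign}
\ord_p(N-e)-\ord_p(N+e)=(-1)^{k-1}s.
\end{equation}

We first compute the component groups geometrically. For $v=\fl$, Lemma \ref{lem:noold} and multiplicity one show that $\MM^0[1/p]$ is free of rank one over $\TT_k[1/p]$. Formula \eqref{eq:mass} gives $\mu=\ord_p(N-e)$. The operator $T_\fl+q_\fl+1$ is invertible on $\MM$, as $q_\fl\not\equiv-1$. The operator $T_\fl-q_\fl-1$ kills $\mathbf 1$ and acts on $\MM^0$ as $z_k$. It is injective there, because the local components of cusp forms are generic. So $\Phi_\fl=\MM^0/(T_\fl-q_\fl-1)\MM$ by \ref{G1}, and
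\begin{equation}\label{eq:Phil}
\len\Phi_\fl=\len\MM^0/z_k\MM^0-\mu=\len\TT_k/(z_k)-\ord_p(N-e).
\end{equation}
For $v=\n$ and $e=1$, Lemma \ref{lem:noold} gives $\MM=\Z_p\mathbf 1$, and we apply \ref{G1}. For $v=\n$ and $e=-1$, we apply \ref{G2} and \eqref{eq:mass}. In both cases
\begin{equation}\label{eq:Phin}
\len\Phi_\n=\ord_p(N+e).
\end{equation}

Next we compute them on the Galois side. By \cite{CarayolH} and Lemma \ref{lem:noold}, $V\otimes\overline\Q_p=\bigoplus_{f\in\mathcal F_{k-1}}\rho_f$. So $V$ is an $E$-module. Take $\tau=\phi_\fl$, and let $V=V_1\oplus V_2$ be the resulting decomposition. Each $V_j[1/p]$ is free of rank one over $\TT_{k-1}[1/p]$. Let $x$ be as in Lemma \ref{lem:local}(ii). The map $x\colon V_2\to V_1$ is injective because each $\rho_f$ is ramified at $\fl$. The map $\gamma\colon V_1\to V_2$ is injective because $\gamma$ generates $C$ and each $\rho_f$ is irreducible. In particular $y_k=x\gamma$ is a nonzerodivisor, and $\Phi_\fl=V_1/xV_2$.

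Since $z_k$ kills $V$, Corollary \ref{cor:gens} shows that $a$ acts on $V$ as $b_0\gamma$ for some $b_0\in B$. Then $b$ acts as $-b_0\gamma b_0$, since $b\gamma=-a^2$. Thus on $V$ we have
\[
\nu=\begin{pmatrix}1&b_0\\0&1\end{pmatrix}\begin{pmatrix}0&0\\ \gamma&0\end{pmatrix}\begin{pmatrix}1&b_0\\0&1\end{pmatrix}^{-1},
\]
and $\Phi_\n\cong V_2/\gamma V_1$. It follows that
\[
\len\Phi_\fl+\len\Phi_\n=\len V_1/x\gamma V_1=\len\TT_{k-1}/(y_k).
\]
Comparing this with \eqref{eq:sign}, \eqref{eq:Phil} and \eqref{eq:Phin} proves the proposition.
\end{proof}

\section{Bootstrapping from level \texorpdfstring{$\n\fl_1\cdots\fl_m$}{nl1...lm}}\label{sec:boot}
The ring $A_0/(\pi_0)$ is zero, so $\mathcal F_0$ is empty. In this section we descend from that level to the level $\n$, and then study the rings we obtain.

\subsection{Commutative algebra lemmas}
We use the following classical fact \cite[Corollary 2.3.10]{BH}. Let $\mathfrak b\subset\mathfrak c$ be ideals of a Noetherian local ring generated by regular sequences of the same length, and let the matrix $L$ express the first sequence in terms of the second. Then
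\begin{equation}\label{eq:det}
(\mathfrak b:\mathfrak c)=\mathfrak b+(\det L).
\end{equation}

\begin{lemma}\label{lem:pf}
Let $k\geq2$ be even, and suppose that $A_k/(z_k)$ has finite length. Then $\pi_k$ generates an ideal isomorphic to $\Z/p^s\Z$, both in $A_k/(z_k)$ and in $A_k$.
\end{lemma}

\begin{proof}
Since $\fz$ kills $\pi_k$, it suffices to show that the annihilator of $\pi_k$ in $A_k/(z_k)$ lies in $\fz$. We work over $\Lambda=P_{k-1}/(H)$. This ring is Gorenstein of dimension $k-1$, and $Z=(Z_1,\dots,Z_{k-1})^t$ is a system of parameters. Write
\[
M_k=\begin{pmatrix}M_{k-1}&-w\\ w^t&0\end{pmatrix},\qquad L=M_{k-1}+ww^t,\qquad\mathfrak b=(LZ),\qquad\mathfrak a=\mathfrak b+(w^tZ).
\]
Then $\Lambda/\mathfrak a=A_k/(z_k)$. The ideal $\mathfrak b$ contains $Z^tLZ=(w^tZ)^2$, so $LZ$ is also a system of parameters. As $\det M_{k-1}=0$, we have
\[
\det L=w^t\,\mathrm{adj}(M_{k-1})\,w=\det M_k=\pi_k^2.
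\]
By \eqref{eq:det} and duality in the Artinian Gorenstein ring $\Lambda/\mathfrak b$, the annihilator of $\pi_k^2$ in that ring is $\fz$.

The last row of $M_k^*$ gives a vector $v$ with $v^tM_{k-1}=0$ and $v^tw=-\pi_k$. Then $v^tLZ=-\pi_kw^tZ$, and hence $\pi_k\mathfrak a\subset\mathfrak b$. If $r\pi_k\in\mathfrak a$, it follows that $r\pi_k^2\in\mathfrak b$, and so $r\in\fz$.
\end{proof}

Consider the affine space over $\overline\F_p$ of pairs $(X,z)$, where $X$ is an alternating $k\times k$ matrix and $z$ is a vector. The locus $\{z\neq0,\ Xz=0\}$ is a vector bundle over $\mathbb A^k\smallsetminus\{0\}$. Its closure $\mathcal V_k$ is an irreducible cone of dimension $\binom k2+1$ and codimension $k-1$, on which $\Pf X$ vanishes.

\begin{lemma}\label{lem:degree}
For $k\geq1$, the cone $\mathcal V_k$ has degree $\frac13(2^k-(-1)^k)$.
\end{lemma}

\begin{proof}
For $k=1$ the cone is a line. Let $k\geq2$, and let $\mathcal Y$ be the scheme defined by the $k-1$ quadrics $(Xz)_1,\dots,(Xz)_{k-1}$. On $\mathcal Y$ we have $z_k(Xz)_k=0$. No component of $\mathcal Y$ lies in $\{z=0\}$, which has codimension $k$. So $\mathcal Y$ has two components, both of codimension $k-1$. One is $\mathcal V_k$. The other is $\mathcal V_{k-1}\times\mathbb A^{k-1}$, where $z_k=0$ and the last column of $X$ is free. At the generic point of the first we have $z_k\neq0$, and at that of the second we have $(Xz)_k\neq0$. So $\mathcal Y$ is smooth at both. B\'ezout's theorem gives $\deg\mathcal V_k+\deg\mathcal V_{k-1}=2^{k-1}$, and the lemma follows by induction.
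\end{proof}

\subsection{Proving the modularity theorems}

\begin{theorem}\label{thm:main}
For $0\leq k\leq m$, the map $A_k/(\pi_k)\to\TT_k$ is an isomorphism.
\end{theorem}

\begin{proof}
Both rings are zero for $k=0$. Let $k\geq1$, assume the result for $k-1$, and put $\ell=\len\TT_{k-1}/(y_k)$.

If $k$ is odd, then $\pi_k=0$. The kernel of $A_{k-1}\to\TT_{k-1}$ is cyclic and killed by $\fz$, so it has length at most $s$. By \eqref{eq:link} we get $\len A_k/(\pi_k,z_k)\leq\ell+s$. If $k$ is even, then $A_{k-1}=\TT_{k-1}$, so $\len A_k/(z_k)=\ell$. By Lemma \ref{lem:pf} we get $\len A_k/(\pi_k,z_k)=\ell-s$.

In both cases Proposition \ref{prop:length} shows that the surjection $A_k/(\pi_k)\to\TT_k$ is an isomorphism modulo $z_k$. Since $z_k$ is a nonzerodivisor in $\TT_k$, its kernel $K$ satisfies $K=z_kK$. By Nakayama's lemma $K=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA:pres}]
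Combine Theorem \ref{thm:R} with the case $k=m$ of Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA:mod}]
We saw in the proof of Theorem \ref{thm:R} that $R$ embeds in $A_m\times\Z_p$, and $\TT$ is its image in $A_m/(\pi_m)\times\Z_p$. So the kernel of $R\to\TT$ is $\fz A_m\cap\pi_mA_m$. If $m$ is odd it is zero, and $\TT^0/\II^0=A_m/\fz A_m=\Z/p^s\Z$.

Let $m$ be even. Then $\pi_mA_m\cong\Z/p^s\Z$, trivially for $m=0$ and by Lemma \ref{lem:pf} otherwise. Its map to $A_m/\fz A_m=\Z/p^s\Z$ is multiplication by $\pi_m(0)$. The kernel of this map is $\ker(R\to\TT)$, and its cokernel is $\TT^0/\II^0$. These are cyclic groups of the same order. They are nonzero exactly when $m>0$, since $M$ has entries in $\m_P$. In all cases the kernel is finite, so $R$ is finite over $\Z_p$.
\end{proof}

\subsection{The structure of \texorpdfstring{$\TT^0$}{T0}}

\begin{proof}[Proof of Theorem \ref{thmA:structure}]
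(i) We prove the claim for every $\TT_k$ with $1\le k\leq m$ and every ordering of $Q$. The rings $\TT_1=P_1/(H)$ and $\TT_2=P_2/(H,\pi_2)$ are complete intersections. Let $k\geq3$. At most one of the variables of $P_k$ lies in $\m_P^2+(H)$. Permuting $\fl_1,\dots,\fl_k$ does not change $\TT_k$, so we may assume that
\begin{equation}\label{eq:notsquare}
Z_k\notin\m_P^2+(H)\quad\text{in }P_k.
\end{equation}

Let $\mathfrak b\subset P_k$ be generated by $H$ and $(M_kZ)_1,\dots,(M_kZ)_{k-1}$, and put $\Lambda=P_k/\mathfrak b$. Note that $\mathfrak b\subset\m_P^2+(H)$. In $\Lambda$ we have $y_kz_k=0$, with $\Lambda/(y_k)=A_k$ and $\Lambda/(z_k)=A_{k-1}$. So $\Lambda$ is finite over $\Z_p$. Having $k$ variables and $k$ relations, it is a flat complete intersection. As $\Lambda/(y_k,z_k)$ is finite, $\Lambda$ is a subring of finite index in $\TT_k\times\TT_{k-1}$. Since $\Lambda$ is Gorenstein, the dualizing modules of the two factors are
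\[
\Hom_\Lambda(\TT_k,\Lambda)=\ker(\Lambda\to\TT_{k-1})=(z_k,\pi_{k-1}),\qquad\Hom_\Lambda(\TT_{k-1},\Lambda)=\ker(\Lambda\to\TT_k).
\]

Let $k$ be odd. Then $\pi_{k-1}\notin(z_k)$ by Lemma \ref{lem:pf}. If the first ideal were principal, $z_k$ would be a nonunit multiple of $\pi_{k-1}$, contradicting \eqref{eq:notsquare}. So $\TT_k$ has type $2$.

Let $k\geq4$ be even. The first ideal is $(z_k)$, so $\TT_k$ is Gorenstein. Suppose that $\TT_k=P_k/\mathfrak c$ with $\mathfrak c$ generated by $k$ elements, and let $L$ be as in \eqref{eq:det}. The module $\mathfrak c/\mathfrak b$ is dualizing for $\TT_{k-1}$, so it needs two generators. Hence $L$ has corank $2$ modulo $\m_P$, and $\det L\in\m_P^2$. But $Z_k\in(\mathfrak b:\mathfrak c)=\mathfrak b+(\det L)$, which contradicts \eqref{eq:notsquare}.

(ii) Let $\widehat\OO$ be the completed local ring of $\mathcal V_m$ at the origin. Its multiplicity is the degree of $\mathcal V_m$. Consider the reductions modulo $p$ of the $\binom m2+1$ elements $X_{ij}-M_{ij}(z)$ and $H(z)$. They lie in the maximal ideal of $\widehat\OO$. By Theorem \ref{thmA:pres}, the quotient of $\widehat\OO$ by them is a quotient of $\TT^0\otimes\overline\F_p$. So they form a system of parameters, of colength at most $\rk_{\Z_p}\TT^0$. The colength of a system of parameters is at least the multiplicity, and Lemma \ref{lem:degree} gives the bound.
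\end{proof}

\begin{remark}
The torsion in Theorem \ref{thmA:mod}(ii) is not caused by the use of pseudorepresentations. The ring $A_m$ is the deformation ring of the representation $\bar\rho$ with formally smooth local conditions, and for even $m$ its torsion ideal is $\pi_mA_m\cong\Z/p^s\Z$. It would be interesting to know whether this ideal is accounted for by Katz Hilbert modular forms modulo $p^s$ that do not lift to characteristic zero. We have not proved this.
\end{remark}

\end{document}
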